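\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bT}{\mathbf T}
\newcommand{\bt}{\mathbf t}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\RU}{\mathrm U}
\newcommand{\RZ}{\mathrm Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\tfrac12}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
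\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Discrete series of strongly tempered models]
{A general form of the Gross--Prasad rule for discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a translation principle for the multiplicities of
Casselman--Wallach representations in strongly tempered spherical models of
real reductive groups, including Whittaker-induced models. As an application,
we compute the multiplicity of every discrete series. It is one or zero
according as the coadjoint orbit meets or misses the image of the moment map.
Each discrete $L$-packet therefore has a unique distinguished member, and we
identify it by root numbers. The proofs use no classification.
\end{abstract}

\maketitle

\section{Spherical models and discrete series}

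This section fixes the models and the representations that we study.
Algebraic groups are identified with their complex points, Lie algebras are
complex, and a subscript $\R$ indicates real points.

Let $G$ be a connected reductive group over $\R$, with a nondegenerate
invariant symmetric form on $\g_\R$. Let $(\mathsf e,\mathsf h,\mathsf f)$ be
an $\mathfrak{sl}_2$-triple in $\g_\R$, possibly zero, such that
$\mathrm{ad}\,\mathsf h$ has even eigenvalues. Write $L$ for the centralizer
of $\mathsf h$, and $U$, $\bar U$ for the unipotent groups given by its
positive and negative eigenspaces. Let $H_0$ be a connected reductive
$\R$-subgroup which centralizes the triple. Put
\[
  H:=H_0U,\qquad \psi:=(\mathsf f,\,\cdot\,)|_{\h},\qquad
  \Sigma:=\{\xi\in\g^*:\ \xi|_\h=\psi\}.
\]
The group $H$ is unimodular. Fix a unitary character $\chi$ of $H_\R$ with
differential $i\psi$. We call $(G,H,\chi)$ a model. When the triple is zero,
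$H$ is reductive and $\Sigma=\h^\perp$. The multiplicity of a
Casselman--Wallach representation $\pi$ of $G_\R$ is
\[
  m(\pi):=\dim\Hom_{H_\R}(\pi,\chi),
\]
where homomorphisms are continuous.

Let $\CB$ be the flag variety of $G$. Let $\bT$ be the abstract Cartan group,
with Lie algebra $\bt$, character lattice $\Lambda$ and Weyl group $W$. For
$\mu\in\Lambda$, let $\CO(\mu)$ be the line bundle on $\CB$ whose fibres have
weight $\mu$. The positive roots are the weights of the tangent bundle, and
$\rho$ is their half sum. For each simple root $\alpha$, the variety $\CB$ is
fibred in projective lines, called $\alpha$-lines. We write $H_b$ and $H_\ell$
for the stabilizers in $H$ of a point $b$ and of such a line $\ell$.

We impose three conditions. The first is
\begin{itemize}
\item[(A1)] $H$ acts simply transitively on an open subset $\Omega$ of $\CB$.
\end{itemize}
Then $H$ has finitely many orbits on $\CB$, by the theorem of Brion and
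Vinberg. If an $\alpha$-line $\ell$ meets $\Omega$, then
$H_\ell\cong\ell\cap\Omega$ is either $\Gm$ or $\Ga$. The second condition is
\begin{itemize}
\item[(A2)] whenever such a group $H_\ell$ is $\Ga$, the character $\psi$ is
nonzero on its Lie algebra.
\end{itemize}
If $H_\ell$ is $\Gm$, it has two fixed points on $\ell$. Their $H$-orbits $D$
and $D'$ have codimension one and are transversal to $\ell$. We call the orbits
obtained in this way colors. At the fixed point $b\in D$, parametrize
$H_b=H_\ell$ so that it acts on the tangent line of $\ell$ with weight one. The
map $H_b\to\bT$ is then a cocharacter $\gamma_D$, and
\[
  \la\alpha,\gamma_D\ra=1,\qquad \gamma_D+\gamma_{D'}=\alpha^\vee .
\]
Let $\Theta$ be the union of the $W$-orbits of all the $\gamma_D$. Its
elements are primitive, and $\Theta=-\Theta$ because
$s_\alpha\gamma_D=-\gamma_{D'}$. The group $H_b$ acts on the tangent space of
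$D$ with determinant one, so $\la2\rho,\gamma_D\ra=1$. Hence
\begin{equation}\label{rho}
  \la\rho,\gamma\ra\in\half+\Z,\qquad\gamma\in\Theta .
\end{equation}
The last condition is
\begin{itemize}
\item[(A3)] no element of $\Theta$ is proportional to a coroot.
\end{itemize}

\begin{rmk}
Conditions (A1) and (A2) describe the strongly tempered spherical varieties of
Wan and Zhang \cite{WZ1,WZ3} for which the Borel subgroup acts generically
freely. All three conditions hold for the Bessel models of special orthogonal
and unitary groups \cite{GGP}. They also hold for the ten models of \cite{WZ1},
after dividing by the center. The ambient groups of these ten models are
\begin{gather}
 \mathrm{GL}_4\times\mathrm{GL}_2,\quad \mathrm{GU}_4\times\mathrm{GU}_2,\quad
 \mathrm{GL}_6,\quad\mathrm{GU}_6,\notag\\
 \mathrm{GSp}_6\times\mathrm{GSp}_4,\quad \mathrm{GSp}_{10},\quad
 \mathrm{GSp}_6\times\mathrm{GL}_2,\quad \mathrm{GSO}_8\times\mathrm{GL}_2,\quad
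 \mathrm{GSO}_{12},\quad E_7.\label{six}
\end{gather}
In these examples, $\Theta$ is the set of nonzero weights of the symplectic
representation $\rho_X$ of the dual group whose central $L$-value is attached
to the period.
\end{rmk}

Suppose now that $G$ has a maximal torus $T$ with $T_\R$ compact. We regard
$\Lambda$ as a lattice in $\ft_\R^*\subset\g_\R^*$, letting $\mu$ stand for the
character $\exp Y\mapsto e^{i\mu(Y)}$. Every regular $\lambda\in\rho+\Lambda$
is the Harish-Chandra parameter of a discrete series $\pi_\lambda$, which we
view as a Casselman--Wallach representation. Its isomorphism class determines,
and is determined by, the coadjoint orbit $O_\lambda:=G_\R\cdot\lambda$.

Each class $\beta\in H^1(\R,H)=H^1(\R,H_0)$ gives a pure inner form
$(G_\beta,H_\beta,\chi_\beta)$ of the model. Here $\chi_\beta$ may be any
unitary character with the correct differential. The packet of $\lambda$ is the
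set of pairs $(\beta,\pi)$, where $\pi$ is a discrete series of $G_{\beta,\R}$
with the same infinitesimal character as $\pi_\lambda$.

\section{Statement of results}

Throughout, $(G,H,\chi)$ is a model satisfying (A1)--(A3).

The Gelfand--Kazhdan criterion, in the form given by Sun and Zhu \cite{SZ1},
is the usual way to prove that $m(\pi)\le1$. It is applied to one model at a
time; see \cite{JSZ,SZ2}, and \cite{CSW,Ge,GMZ} for recent work. Such a bound
leaves open the question of which representations have a period. We answer
this question for the discrete series of all our models at once.

The main tool applies to all representations with regular infinitesimal
character, tempered or not. For $\lambda'-\lambda\in\Lambda$, let
$\CT_\lambda^{\lambda'}$ be the translation functor. It tensors with the
irreducible algebraic representation of extremal weight $\lambda'-\lambda$, and
then projects to the generalized infinitesimal character $\lambda'$.

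\begin{thm}\label{translation}
Let $\lambda,\lambda'\in\bt^*$ be regular, with $\lambda'-\lambda\in\Lambda$.
Assume that
\begin{itemize}
\item[(a)] $\la\lambda,\alpha^\vee\ra$ and $\la\lambda',\alpha^\vee\ra$ have
the same sign for every root $\alpha$ for which they are integers; and
\item[(b)] $\la\lambda,\gamma\ra$ and $\la\lambda',\gamma\ra$ have the same
sign for every $\gamma\in\Theta$ for which they lie in $\half+\Z$.
\end{itemize}
Then $m(\CT_\lambda^{\lambda'}\pi)=m(\pi)$ for every Casselman--Wallach
representation $\pi$ with infinitesimal character $\lambda$.
\end{thm}

In particular, the multiplicities of all irreducible representations with
regular infinitesimal character in $\rho+\Lambda$ are determined by finitely
many of them.

\begin{rmk}
For the restriction problems of general linear and unitary groups, the
stability of multiplicities between such walls was found by Kobayashi and Speh
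\cite{KS}, who call the walls fences. A related phenomenon for quantum
Hamiltonian reductions is studied by McGerty and Nevins \cite{MN}. The
reduction to colors by simple reflections, which we use below, comes from Knop
\cite{Kn} and Sakellaridis \cite{Sa}.
\end{rmk}

Our main result says that the orbit method is exact for every discrete series,
however small its parameter.

\begin{thm}\label{orbit}
Assume that $G_\R$ has a compact Cartan subgroup. For every discrete series
$\pi_\lambda$ of $G_\R$,
\[
  m(\pi_\lambda)=
  \begin{cases}
    1,&\text{if }O_\lambda\cap\Sigma\neq\emptyset,\\
    0,&\text{if }O_\lambda\cap\Sigma=\emptyset.
  \end{cases}
\]
\end{thm}

\begin{rmk}
Asymptotic results in this direction are known. Nelson and Venkatesh \cite{NV}
relate Gan--Gross--Prasad periods to $O_\lambda\cap\h^\perp$ for large generic
parameters. Delorme, Knop, Kr\"otz and Schlichtkrull \cite{DKKS}, and Harris
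and Oshima \cite{HO}, obtain discrete spectrum from elliptic elements of
$\h^\perp$. The semiclassical arguments of Section \ref{s4} are of the same
kind as those of \cite{NV,HO}. It is Theorem \ref{translation} which turns them
into an exact statement.
\end{rmk}

To name the distinguished representation, let $\lambda\in\rho+\Lambda$ be
regular, and let $\alpha$ be a simple root for the positive system defined by
$\lambda$. Put
\[
  \Theta_\alpha:=\{\gamma\in\Theta:\ \la\alpha,\gamma\ra\text{ is odd}\},
  \qquad q_\alpha:=\tfrac14\,\#\Theta_\alpha .
\]
By (A3), the set $\Theta_\alpha$ is a disjoint union of quadruples
$\{\pm\gamma,\pm s_\alpha\gamma\}$, so $q_\alpha$ is an integer. Consider the
symplectic representation
\[
  V_\alpha(\lambda):=\bigoplus_{\gamma\in\Theta_\alpha,\ \la\lambda,\gamma\ra>0}
  \mathrm{Ind}_{W_\C}^{W_\R}\,(z/|z|)^{2\la\lambda,\gamma\ra}
\]
of the Weil group of $\R$. In the examples, this is the $(-1)$-eigenspace of
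the element $\alpha(-1)$ of the dual torus, in the composite of $\rho_X$ with
the Langlands parameter of $\pi_\lambda$. Its root number is
\begin{equation}\label{eps}
  \varepsilon(\half,V_\alpha(\lambda))=
  \prod_{\gamma\in\Theta_\alpha,\ \la\lambda,\gamma\ra>0}
  (-1)^{\la\lambda,\gamma\ra+\frac12}.
\end{equation}

\begin{cor}\label{dichotomy}
Assume that $G_\R$ has a compact Cartan subgroup, and let
$\lambda\in\rho+\Lambda$ be regular.
\begin{itemize}
\item[(a)] Exactly one member $(\beta,\pi)$ of the packet of $\lambda$ has
nonzero multiplicity, and that multiplicity is one.
\item[(b)] For the Harish-Chandra parameter of this member, a simple root
$\alpha$ is compact if and only if
\[
  (-1)^{q_\alpha\la\lambda,\alpha^\vee\ra}\,
  \varepsilon(\half,V_\alpha(\lambda))=-1 .
\]
\end{itemize}
\end{cor}

If $G$ is adjoint, the set of compact simple roots determines both $G_\beta$
and $\pi$. For the six models in \eqref{six}, every $q_\alpha$ is $2$, $4$, $6$
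or $8$. Thus the sign in (b) is the root number itself.

\begin{rmk}
(A) For orthogonal groups, a rule of this form was predicted by Gross and
Prasad \cite{GP}, following Prasad's work on trilinear forms \cite{Pr}. For the
Bessel models of real classical groups, the local conjecture of \cite{GGP} is a
theorem; see \cite{BP,He,Xu,CL}. Wan and Zhang \cite{WZ2,WZ3} conjectured an
epsilon dichotomy for strongly tempered spherical varieties. Their archimedean
results for the ten models assume a geometric multiplicity formula. To our
knowledge, that formula has not been established over $\R$ for the models
\eqref{six}. Corollary \ref{dichotomy} is unconditional, and is not limited to
a list of models.

\noindent(B) We do not compute $m(\pi)$ outside the discrete series, and we do
not treat models which involve a Weil representation.
\end{rmk}

\section{Proof of Theorem \ref{translation}}\label{s3}

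Until its last paragraph, this section is algebraic. Nothing in it changes if
$\psi$ is multiplied by a nonzero complex number.

Call an orbit $H\cdot b\subset\CB$ relevant if $\psi$ vanishes on $\h_b$. Let
$S_b\subset\bT$ be the image of the identity component $H_b^\circ$. A maximal
torus of $H_b^\circ$ maps isomorphically onto $S_b$.

\begin{lem}\label{orbits}
If $H\cdot b\neq\Omega$ is relevant, then $S_b$ contains the image of an
element of $\Theta$.
\end{lem}

\begin{proof}
We use descending induction on the dimension of the orbit. Since the orbit is
not dense, there is a simple root $\alpha$ such that it meets the $\alpha$-line
$\ell$ through $b$ in a finite set. Then $H_\ell^\circ$ fixes $b$. Choose $b'$
in the open $H_\ell$-orbit of $\ell$. We have $H_{b'}^\circ\subset H_b$. So
$H\cdot b'$ is a relevant orbit of larger dimension, and
$s_\alpha S_{b'}\subset S_b$.

If $b'\notin\Omega$, the induction hypothesis applies. If $b'\in\Omega$, then
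$H_b=H_\ell$ is $\Gm$ or $\Ga$. Relevance and (A2) exclude $\Ga$. Hence
$H\cdot b$ is a color, and the assertion holds by definition.
\end{proof}

Let $q:\g^*\to\fc:=\bt^*/W$ be the invariant map, and put
$\Sigma_c:=\Sigma\cap q^{-1}(c)$. Let $\fc^\circ\subset\fc$ be the image of the
complement of the hyperplanes $\gamma^\perp$, $\gamma\in\Theta$.

\begin{lem}\label{fibres}
The map $q:\Sigma\to\fc$ is flat, and $\C[\Sigma]^H=\C[\fc]$. Over $\fc^\circ$
it is smooth, its fibres consist of regular elements of $\g^*$, and $H$ acts
simply transitively on each fibre.
\end{lem}

\begin{proof}
View $\lambda\in\bt^*$ as a character of the Borel subalgebra $\mathfrak b$
attached to each $b\in\CB$, and put
\[
  Z_\lambda:=\{(\xi,b)\in\Sigma\times\CB:\ \xi|_{\mathfrak b}=\lambda\}.
\]
This variety maps onto $\Sigma_c$, where $c$ is the class of $\lambda$. Its
fibre over $b$ is nonempty exactly when $\lambda=\psi$ on $\h_b$. This means
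that $H\cdot b$ is relevant and that $\lambda$ vanishes on the Lie algebra of
$S_b$. The fibre is then an affine space, whose dimension is the codimension of
$H\cdot b$. Hence
\[
  \dim\Sigma_c\le\dim\CB=\dim\Sigma-\dim\fc ,
\]
and $q|_\Sigma$ is flat.

If $c\in\fc^\circ$, Lemma \ref{orbits} shows that $Z_\lambda\cong\Omega\cong H$,
which is affine. The fibres of $Z_\lambda\to\Sigma_c$ are Springer fibres,
which are connected and projective. They are therefore points. So $\Sigma_c$ is
a free $H$-orbit of regular elements. For $\xi\in\Sigma_c$, freeness gives
$\g\cdot\xi+\h^\perp=\g^*$. As $q$ is smooth at $\xi$ and the kernel of its
differential is $\g\cdot\xi$, the map $q|_\Sigma$ is smooth there.

Finally, fix $b\in\Omega$, and let $(\xi(\lambda),b)$ be the point of
$Z_\lambda$ above it. If $p\in\C[\Sigma]^H$, then $p(\xi(\lambda))$ is a
polynomial in $\lambda$. Since the generic fibre is one orbit, this polynomial
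is $W$-invariant, and its pull-back to $\Sigma$ is $p$.
\end{proof}

By an equivariant module we mean a $\g$-module with a compatible algebraic
action of $H$ whose differential is $Y\mapsto Y-\psi(Y)$. The module
\[
  \CP:=\RU(\g)\big/\textstyle\sum_{Y\in\h}\RU(\g)(Y-\psi(Y))
\]
is equivariant for the adjoint action, and $\Hom(\CP,E)=E^H$.

\begin{lem}\label{free}
The functor $E\mapsto E^H$ is exact on equivariant modules, and
$\CP^H=\RZ(\g)$. For every finite dimensional algebraic representation $F$ of
$G$, the space $(F\otimes\CP)^H$ is free of finite rank over $\RZ(\g)$, which
acts on the second factor.
\end{lem}

\begin{proof}
We use the following facts from \cite{GG}.
\begin{itemize}
\item Equivariant modules have no higher $U$-cohomology.
\item The finite $W$-algebra $\mathcal W$ of the triple has a nonnegative
filtration. Its associated graded algebra is the ring of functions on the
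Slodowy slice $\mathcal S$.
\item The action map
$U\times\mathcal S\to\{\xi:\xi|_{\mathfrak u}=\psi|_{\mathfrak u}\}$ is an
isomorphism.
\end{itemize}
Since $H_0$ is reductive, the first fact gives exactness.

We have $\CP^U=\mathcal W/\mathcal W\h_0$. A basis of $\h_0$ gives independent
linear coordinates on $\mathcal S$. Therefore
$\mathrm{gr}\,\CP^U=\C[\mathcal S\cap\Sigma]$, and
$\Sigma\cong U\times(\mathcal S\cap\Sigma)$. By Lemma \ref{fibres}, this graded
ring is flat over its ring of $H_0$-invariants, which is $\C[\fc]$. Each of its
$H_0$-isotypic components is thus free of finite rank over $\C[\fc]$. The same
follows for $\CP^U$ over $\RZ(\g)$, and $\CP^H=\RZ(\g)$.

Now filter $F$ by the eigenvalues of $\mathsf h$, with graded pieces $F_j$.
Then $(F\otimes\CP)^H$ has a filtration whose quotients are the free modules
$(F_j\otimes\CP^U)^{H_0}$.
\end{proof}

Let $\CM_\lambda$ be the category of equivariant modules with infinitesimal
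character $\lambda$, and let $\CP_\lambda$ be the largest quotient of $\CP$ in
it. By Lemma \ref{free}, $\CP_\lambda$ is projective in $\CM_\lambda$, and it
is generated by the line $\CP_\lambda^H$. It therefore has a unique simple
quotient $E_\lambda$. This is the only simple object of $\CM_\lambda$ with a
nonzero $H$-invariant vector.

Call $\lambda$ dominant if $\la\lambda,\alpha^\vee\ra$ is not a negative
integer for any positive root $\alpha$. For regular dominant $\lambda$,
localization \cite{BB1} identifies $\CM_\lambda$ with the category of
$(H,\psi)$-equivariant $\CD_\lambda$-modules on $\CB$. Here $\CD_\lambda$ is
the sheaf of differential operators twisted by $\lambda-\rho$. If $\lambda+\mu$
is also regular dominant, with $\mu\in\Lambda$, then
$\CT=\CT_\lambda^{\lambda+\mu}$ is an equivalence, which corresponds to
tensoring with $\CO(\mu)$. In this situation we call $(\lambda,\mu)$ good if
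$\CT E_\lambda\cong E_{\lambda+\mu}$. By the uniqueness of projective covers,
this is equivalent to
\[
  \CT\CP_\lambda\cong\CP_{\lambda+\mu}.
\]

A simple equivariant $\CD_\lambda$-module is the minimal extension of an
irreducible equivariant connection on an orbit. The orbit $\Omega$ carries
exactly one such connection. Another orbit $H\cdot b$ carries one only if it is
relevant and $\lambda-\rho$ is integral on $S_b$. Call a hyperplane special if
it has the form
\[
  \la\lambda,\gamma\ra=c,\qquad\gamma\in\Theta,\quad c\in\half+\Z .
\]
By Lemma \ref{orbits} and \eqref{rho}, the category $\CM_\lambda$ has only one
simple object when $\lambda$ lies on no special hyperplane. In that case
$(\lambda,\mu)$ is good.

Fix a countable subfield $k$ of $\C$ over which all our data are defined. The
word generic will mean generic over $k$.

\begin{lem}\label{wall}
Let $\lambda$ be a generic point of a special hyperplane
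$\la\,\cdot\,,\gamma\ra=c$, and let $\mu\in\Lambda$. If
$\la\lambda+\mu,\gamma\ra$ has the same sign as $c$, then $(\lambda,\mu)$ is
good.
\end{lem}

\begin{proof}
By (A3), no coroot takes an integer value on $\lambda$. Hence every $w\lambda$,
$w\in W$, is regular dominant. Write $\Delta_wE$ for the localization of
$E\in\CM_\lambda$ at $w\lambda$. Then
$\Delta_w\CT E=\Delta_wE\otimes\CO(w\mu)$. We may assume that $\CM_\lambda$ has
at least two simple objects. By symmetry, we may also assume that
$|\la\lambda+\mu,\gamma\ra|\le|c|$.

For a simple root $\alpha$, the module $\Delta_{s_\alpha w}E$ is obtained from
$\Delta_wE$ by the intertwining functor \cite{BB2}. This functor is a twisted
Radon transform along the $\alpha$-lines, and on each line it takes a module
with finite nonempty support to one with full support. Suppose that $E$ is
simple and that the support of $\Delta_wE$ is not a union of $\alpha$-lines.
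Then the support of $\Delta_{s_\alpha w}E$ is the union of the $\alpha$-lines
which meet it, so its dimension is larger by one. Repeating this step, we reach
a localization of $E$ with full support.

Apply this first to a simple object other than $E_\lambda$. For the resulting
$w$, the module $\Delta_wE_\lambda$ does not have full support, since only one
simple module does. Now apply the procedure to $E_\lambda$, starting from this
$w$, and stop one step before the end. The support is then the closure of a
relevant orbit of codimension one which is not open in its union of
$\alpha$-lines, for some $\alpha$. As in Lemma \ref{orbits}, this orbit is a
color. We have found $w$ and a color $D$ such that $\Delta_wE_\lambda$ has
support $\overline D$. In particular $\la w\lambda,\gamma_D\ra\in\half+\Z$.
Since $\lambda$ is generic and the elements of $\Theta$ are primitive,
\[
  w^{-1}\gamma_D=\pm\gamma .
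\]

Let $t\in\half+\Z$, and let $\nu$ be generic on the hyperplane
$\la\nu,\gamma_D\ra=t$. The stabilizers on $D$ are connected, so there is a
unique simple equivariant $\CD_\nu$-module $\CL(\nu)$ with support
$\overline D$. Generic points of the hyperplane are conjugate under
$\mathrm{Aut}(\C/k)$. Hence the existence of a nonzero $H$-invariant global
section of $\CL(\nu)$ depends only on $t$. Let $I$ be the set of $t$ for which
such a section exists. We claim that
\begin{equation}\label{interval}
  t\in I\ \Rightarrow\ t<0,\qquad\qquad
  t\in I,\ t+1<0\ \Rightarrow\ t+1\in I .
\end{equation}

Near $D$, filter $\CL(\nu)$ by the order $j\ge1$ of the pole along $D$. The
$j$-th graded piece is an equivariant line bundle on $D$. The stabilizer $\Gm$
acts on its fibre with weight
\[
  \la\nu-\rho,\gamma_D\ra+j=t-\half+j .
\]
A nonzero invariant global section stays nonzero near $D$, because $\CL(\nu)$
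is simple. Its order of pole must be $j=\half-t$, and so $t<0$.

The determinant of the action map from $\h$ to the tangent bundle of $\CB$ is
an $H$-invariant section of $\CO(2\rho)$. It vanishes along $D$ to order
$\la2\rho,\gamma_D\ra=1$. Multiplication by it is an $H$-equivariant map
$\CL(\nu)\to\CL(\nu+2\rho)$, which takes a pole of order $j\ge2$ to a pole of
order $j-1$. This proves \eqref{interval}.

Since $E_\lambda^H\ne0$, the number $\la w\lambda,\gamma_D\ra$ lies in $I$, and
is negative. Our assumptions on $\mu$ then give
\[
  \la w\lambda,\gamma_D\ra\le\la w(\lambda+\mu),\gamma_D\ra<0 .
\]
By \eqref{interval}, the module $\Delta_w\CT E_\lambda=\CL(w(\lambda+\mu))$ has
a nonzero invariant section. Hence $\CT E_\lambda\cong E_{\lambda+\mu}$.
\end{proof}

The next lemma reduces the general case to the one just treated.

\begin{lem}\label{divisor}
Let $\mu\in\Lambda$, and let $\lambda$ and $\lambda+\mu$ be regular dominant.
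There is a rational function $p$ on $\bt^*$, regular at $\lambda$, such that
for all $\nu$ near $\lambda$, the pair $(\nu,\mu)$ is good if and only if
$p(\nu)\ne0$.
\end{lem}

\begin{proof}
Let $R$ be the ring of functions on a small affine Zariski neighborhood of
$\lambda$. Let $\CP_R$ and $\CP'_R$ be the base changes of $\CP$ along the maps
$\RZ(\g)\to R$ given by the infinitesimal characters $\nu$ and $\nu+\mu$.
Let $F$ be irreducible with extremal weight $\mu$.

By Kostant's theorem \cite{Ko}, the infinitesimal characters which occur in
$F\otimes\CP_R$ are the $\nu+\mu_1$, where $\mu_1$ is a weight of $F$. At
$\nu=\lambda$, only $\mu_1=\mu$ gives a $W$-conjugate of $\lambda+\mu$; see
\cite[Chapter 2]{Ja}. After shrinking the neighborhood, $F\otimes\CP_R$
therefore has a direct summand $\CT\CP_R$ with infinitesimal character
$\nu+\mu$, which specializes to $\CT\CP_\nu$. In the same way,
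$F^*\otimes\CP'_R$ has a direct summand $\CT'\CP'_R$ with infinitesimal
character $\nu$. By adjunction,
\[
  B:=\Hom(\CP'_R,\CT\CP_R)=(\CT\CP_R)^H,\qquad
  B':=\Hom(\CT\CP_R,\CP'_R)=(\CT'\CP'_R)^H .
\]

By Lemma \ref{free}, both are finitely generated projective $R$-modules, and
their formation commutes with specialization. They have rank one, because
$(\nu,\mu)$ is good away from the special hyperplanes. Shrink the neighborhood
so that both are free. The composite of two generators is an element $p$ of
$\mathrm{End}(\CP'_R)=R$. We have $p(\nu)\neq0$ exactly when $\CP_{\nu+\mu}$ is
a direct summand of $\CT\CP_\nu$. As $\CT\CP_\nu$ is indecomposable, this means
that $(\nu,\mu)$ is good.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{translation}]
By (a), after conjugating by $W$ we may assume that $\lambda$ and
$\lambda'=\lambda+\mu$ are both dominant. Suppose that $(\lambda,\mu)$ is not
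good. By Lemma \ref{divisor}, $(\nu,\mu)$ fails to be good for all $\nu$ on a
hypersurface germ at $\lambda$. This germ is contained in the countable union
of the special hyperplanes. It therefore contains the germ of one of them, say
$\la\,\cdot\,,\gamma\ra=c$. Choose $\nu$ near $\lambda$ and generic on this
hyperplane. Then $\la\nu,\gamma\ra=\la\lambda,\gamma\ra$ and
$\la\nu+\mu,\gamma\ra=\la\lambda',\gamma\ra$ have the same sign, by (b). This
contradicts Lemma \ref{wall}. Hence
\begin{equation}\label{iso}
  \CT_\lambda^{\lambda'}\CP_\lambda\cong\CP_{\lambda'} .
\end{equation}

Apply \eqref{iso} to $-\lambda$ and $-\lambda'$, with $-i\psi$ in place of
$\psi$, and twist the action of $H_\R$ on both sides by $\chi^{-1}$. If $\pi'$
is the continuous dual of $\pi$, then
\[
  \Hom_{H_\R}(\pi,\chi)=\Hom_{\g,H_\R}(\CP_{-\lambda},\pi').
\]
The functor $\CT_{-\lambda}^{-\lambda'}$ is an equivalence on all $\g$-modules
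with infinitesimal character $-\lambda$. It respects compatible actions of
$H_\R$, and it takes $\pi'$ to $(\CT_\lambda^{\lambda'}\pi)'$. The theorem
follows.
\end{proof}

\section{Proof of Theorem \ref{orbit}}\label{s4}

By a chamber we mean a connected component of the complement in $\ft_\R^*$ of
the root hyperplanes and the hyperplanes $\gamma^\perp$, $\gamma\in\Theta$. By
\eqref{rho}, every Harish-Chandra parameter lies in a chamber. Translation
within a Weyl chamber takes $\pi_\lambda$ to $\pi_{\lambda'}$ \cite{Zu}.
Theorem \ref{translation} therefore shows that $m(\pi_\lambda)$ has a constant
value $m(C)$ on each chamber $C$. We compute $m(C)$ by letting $\lambda$ tend
to infinity.

Put $X:=H_\R\backslash G_\R$. Let $\mathrm L^2(X,\chi)$ be the unitary
representation induced from $\chi$.

\begin{lem}\label{square}
For a discrete series $\pi$, the number $m(\pi)$ is the multiplicity of its
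Hilbert completion in $\mathrm L^2(X,\chi)$.
\end{lem}

\begin{proof}
An embedding in $\mathrm L^2(X,\chi)$ gives a functional, by evaluating smooth
vectors at $1$. We must show conversely that $g\mapsto\eta(gv)$ is square
integrable on $X$, continuously in $v$, for each
$\eta\in\Hom_{H_\R}(\pi,\chi)$.

The group $U$ is simply transitive on the open cell of $G/L\bar U$. So $H_0$ is
simply transitive on an open subset of the flag variety of $L$. For a simple
root of $L$, the group $H_\ell$ in (A2) may be taken in $H_0$, and hence is
$\Gm$. For any other simple root, it is the corresponding root subgroup of $U$,
on which $\psi$ is therefore nonzero.

Thus every simple root of $L$ is a spherical root of $L/H_0$ \cite{Lu}, and
$L/H_0$ is wavefront. The polar decomposition \cite{KKSS1,KK} then takes the
following form. There are a minimal parabolic subgroup $MAN_L$ of $L_\R$, a
finite set $\mathcal F\subset L_\R$, and a compact set $\mathcal K\subset L_\R$
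such that
\[
  L_\R=H_{0,\R}\,\mathcal F A_L^+\,\mathcal K,
\]
and $H_{0,\R}fMAN_L$ is open for all $f\in\mathcal F$. Here $A_L^+$ is the
closed positive chamber for $N_L$. Put $P_0:=MAN_L\bar U_\R$. Let $A^+$ be its
closed positive chamber, and let $\delta(a)$ be the determinant of $\Ad(a)$ on
its nilradical. By the Iwasawa decomposition,
$G_\R=H_\R\mathcal FA_L^+\mathcal K'$ with $\mathcal K'$ compact. The volume
estimate of \cite{KKSS2} for $L/H_0$ shows that the image of $fa\mathcal K'$ in
$X$ has volume $O(\delta(a))$.

After conjugating $H$ by $f$, we may assume that $H_\R P_0$ is open. It then
suffices to find, for each $s>0$, a continuous seminorm $|\cdot|$ on $\pi$ with
\begin{equation}\label{decay}
  |\eta(av)|\le\delta(a)^{-1/2}(1+\|\log a\|)^{-s}\,|v|,\qquad a\in A_L^+ .
\end{equation}

Take a parametrix on $P_0$ for a high power $Q\in\RU(\mathfrak p_0)$ of a
Laplacian. It gives
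\[
  \eta=\eta\,\pi(\varphi_1)\pi(Q)+\eta\,\pi(\varphi_2),
\]
where $\varphi_1$ and $\varphi_2$ are compactly supported densities on $P_0$,
differentiable as many times as we wish. Since $\eta$ is equivariant and
$H_\R P_0$ is open, we may replace them by equally differentiable compactly
supported densities on $G_\R$. Hence $\eta\,\pi(\varphi_j)$ is the inner
product with a vector of Sobolev order as high as we wish. Matrix coefficients
of a discrete series map continuously into the Harish-Chandra Schwartz space
\cite{Wa}. Moreover $\Ad(a^{-1})Q$ is bounded for $a\in A^+$. This proves
\eqref{decay} on $A^+$.

For general $a\in A_L^+$, write $a=a_1a_2$, where $a_2^\alpha=\min(a^\alpha,1)$
for each simple root $\alpha$ of $P_0$. Then $a_1\in A^+$. Applying
\eqref{decay} to $a_1$ and $a_2v$, we obtain the required bound up to fixed
powers of the numbers $\max(a^{-\alpha},1)$, where $\alpha$ is simple and not a
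root of $L$. For such an $\alpha$, the second paragraph of the proof shows that
there is $Y\in\g_{-\alpha}\subset\mathfrak u$ with $\psi(Y)\ne0$. (Apply it to
a Borel subgroup of the complexification of $P_0$ which lies in $\Omega$.)
Repeated use of
\[
  \eta(aYv)=i\psi(Y)\,a^{-\alpha}\,\eta(av)
\]
removes the unwanted powers.
\end{proof}

For $x=H_\R g\in X$, put $\Sigma_x:=g^{-1}\Sigma_\R$. The twisted cotangent
bundle
\[
  \mathbf M:=\{(x,\xi):\ x\in X,\ \xi\in\Sigma_x\}
\]
is a symplectic manifold with moment map $\Phi(x,\xi)=\xi$. On a symplectic
manifold of dimension $2j$, we use the Liouville measure
$(\omega/2\pi)^j/j!$. On $\ft_\R^*$ we use the measure $d\nu$ for which
$\Lambda$ has covolume one.

\begin{lem}\label{real}
\textup{(a)} For each real point $c$ of $\fc^\circ$, there is exactly one class
$\beta(c)\in H^1(\R,H)$ for which the twisted form of $\Sigma_c$ has a real
point. Its real points form one orbit of $H_{\beta(c),\R}$. The function
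$\beta(c)$ is locally constant.

\textup{(b)} Let $C$ be a chamber. Then $G_\R\cdot C$ is either disjoint from
$\Phi(\mathbf M)$ or contained in it. In the second case $\Phi$ is proper over
$G_\R\cdot C$, and
\[
  \int_{\mathbf M}a\circ\Phi=\int_C\Big(\int_{O_\nu}a\Big)\,d\nu,
  \qquad a\in C_c(G_\R\cdot C).
\]
\end{lem}

\begin{proof}
By Lemma \ref{fibres}, $\Sigma_c$ is an $H$-torsor over $\R$. This gives the
first two assertions of (a). The sets $\{c:\beta(c)=\beta\}$ are open by
smoothness, which gives the third.

By (a) and smoothness, either $\Sigma_\R$ has no point over $q(C)$, or it has
local sections $\sigma$ near every point of $q(C)$. In the latter case,
$\Phi^{-1}(\xi)$ is identified with $\{g\in G_\R:g\xi=\sigma(q(\xi))\}$. This
set is either empty or a torsor under the stabilizer of $\xi$, which is a
compact torus. It varies locally trivially with $\xi$. This gives the
alternative in (b), and properness. Finally, in the second case $\Phi^{-1}(C)$
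is a principal $T_\R$-bundle over $C$, with moment map $\Phi$, and
$\Phi^{-1}(G_\R\cdot C)=G_\R\times_{T_\R}\Phi^{-1}(C)$. The integration formula
is the decomposition of the Liouville measure along this symplectic cross
section.
\end{proof}

Put $e(C):=1$ if $C\subset\Phi(\mathbf M)$, and $e(C):=0$ otherwise. Theorem
\ref{orbit} is the statement that $m(C)=e(C)$.

For $N>0$, a suitable element of $\exp(\R\mathsf h)$ normalizes $H$ and carries
$\chi$ to a character $\chi_N$ with differential $iN\psi$. Thus the
representation $R_N$ of $G_\R$ on $\mathrm L^2(X,\chi_N)$ is equivalent to
$\mathrm L^2(X,\chi)$. Put $d:=\dim_\C\CB$ and $r:=\dim T$. By (A1), we have
$\dim X=d+r$.

\begin{lem}\label{upper}
We have $m(C)\le e(C)$.
\end{lem}

\begin{proof}
Fix $\xi_0\in C$, and an orthonormal basis $\{Y_j\}$ for a Euclidean norm on
$\g_\R$. By Lemma \ref{real}, there are $\epsilon_0>0$ and a compact set
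$X_0\subset X$ such that $\mathrm{dist}(\xi_0,\Sigma_x)\ge\epsilon_0$ for
$x\notin X_0$. Choose $\kappa\in C_c^\infty(X)$ with $0\le\kappa\le1$ and
$\kappa=1$ on $X_0$.

If $Y$ lies in the Lie algebra of the stabilizer of $x$, then $N^{-1}R_N(Y)$
acts at $x$ by the scalar $i\xi(Y)$, for any $\xi\in\Sigma_x$. For every smooth
vector $u$, it follows that
\[
  \mathrm{dist}(\xi_0,\Sigma_x)^2\,|u(x)|^2\le
  \sum_j\big|\big((N^{-1}R_N(Y_j)-i\xi_0(Y_j))u\big)(x)\big|^2 .
\]
Integrating over the complement of $X_0$ gives
\begin{equation}\label{local}
  \|\kappa u\|^2\ge\|u\|^2-\epsilon_0^{-2}
  \sum_j\|(N^{-1}R_N(Y_j)-i\xi_0(Y_j))u\|^2 .
\end{equation}

Let $0<\epsilon<\epsilon_0$ be small. Let $a\ne0$ be a smooth function on
$\g_\R^*$, supported in the ball of radius $\epsilon$ about $\xi_0$. Write
$a(\xi)=\int\check a(Y)e^{i\xi(Y)}\,dY$. Define a measure on $G_\R$ by
\[
  \Op_N(a):=\int_{\g_\R}\check a(Y)\,\vartheta(Y/N)\,\delta_{\exp(Y/N)}\,dY,
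\]
where $\vartheta$ is a fixed cutoff with small support, equal to one near zero.
By the Campbell--Hausdorff formula, the two products of $\Op_N(a)$ with its
adjoint are measures of the same form, with a slightly larger cutoff. Their
symbols tend to $|a|^2$ in the Schwartz topology. Similarly, multiplication by
$N^{-1}Y$ multiplies the symbol by $i\xi(Y)$ in the limit. See \cite{NV} for
this calculus.

Rossmann's formula \cite{Ro} says that near the identity, the character of
$\pi_\lambda$, multiplied by the square root of the Jacobian of $\exp$, is the
Fourier transform of the Liouville measure of $O_\lambda$. It gives
\begin{align*}
  \|\pi_\lambda(\Op_N(a))\|_\HS^2
   &=N^d\Big(\int_{O_{\lambda/N}}|a|^2+o(1)\Big),\\
  \sum_j\|\pi_\lambda\big((N^{-1}Y_j-i\xi_0(Y_j))\Op_N(a)\big)\|_\HS^2
   &=N^d\Big(\int_{O_{\lambda/N}}\|\xi-\xi_0\|^2|a|^2+o(1)\Big),
\end{align*}
uniformly for $\lambda/N$ in a compact subset of $C$.

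The kernel of $R_N(\Op_N(a)\Op_N(a)^*)$ at a point $(x,x)$ is an integral over
the stabilizer of $x$, against the conjugate of $\chi_N$. Apply Fourier
inversion on the Lie algebra of the stabilizer, uniformly for $x$ in the
support of $\kappa$. We obtain
\[
  \|\kappa\,R_N(\Op_N(a))\|_\HS^2
  =N^{d+r}\Big(\int_{\mathbf M}\kappa^2\,|a\circ\Phi|^2+o(1)\Big).
\]

Let $C_0\subset C$ be a closed ball whose $G_\R$-saturation contains the
support of $a$, and let $m\le m(C)$ be a nonnegative integer. By Lemma
\ref{square}, $R_N$ contains $m$ orthogonal copies of $\pi_\lambda$ for each
$\lambda\in(\rho+\Lambda)\cap NC_0$. Copies with different $\lambda$ are
orthogonal. Sum \eqref{local} over the images under $\Op_N(a)$ of orthonormal
bases of all these copies. The sum of the left sides is at most
$\|\kappa R_N(\Op_N(a))\|^2_\HS$. Divide by $N^{d+r}$ and let $N\to\infty$. The
sum over $\lambda$ is a Riemann sum, and we get
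\[
  m\Big(1-\frac{\epsilon^2}{\epsilon_0^2}\Big)
  \int_C\Big(\int_{O_\nu}|a|^2\Big)d\nu\ \le\ \int_{\mathbf M}|a\circ\Phi|^2
  \ =\ e(C)\int_C\Big(\int_{O_\nu}|a|^2\Big)d\nu .
\]
The double integral is positive. Letting $\epsilon\to0$ proves the lemma.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{orbit}]
It remains to show that $m(C)\ge1$ when $e(C)=1$. Choose $\xi_0\in C$ which
lies in no proper rational subspace of $\ft_\R^*$, and choose $x_0\in X$ with
$\xi_0\in\Sigma_{x_0}$. In local coordinates $y$ centered at $x_0$, and in a
local trivialization, form the unit vectors
\[
  u_N(y)=c_N\,\phi(\sqrt N\,y)\,e^{iN\la\zeta,y\ra}\in\mathrm L^2(X,\chi_N).
\]
Here $\phi$ is a bump function, and the covector $\zeta$ represents the point
$(x_0,\xi_0)$ of $\mathbf M$. Let $p$ be a homogeneous invariant polynomial of
degree $j$ on $\g^*$, with symmetrization $z_p\in\RZ(\g)$. Differentiation
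shows that
\[
  \|N^{-j}R_N(z_p)u_N-p(i\xi_0)u_N\|\longrightarrow0 .
\]
Apply this to a set of generators $p$, and decompose $\mathrm L^2(X,\chi)$ as a
direct integral. It follows that for large $N$, a set of irreducible unitary
representations of positive measure has infinitesimal character within $o(N)$
of the class of the weight $N\xi_0$.

These representations are discrete series. Indeed, consider the Langlands
parameter of an irreducible unitary representation. The real part of its
continuous parameter is bounded by a constant depending only on $G$, because
the matrix coefficients are bounded \cite[Chapter IV]{BW}. If the Cartan
subgroup of the parameter is not compact, the real part of the infinitesimal
character thus lies within a bounded distance of one of finitely many proper
rational subspaces. For large $N$, our choice of $\xi_0$ excludes this. So the
Cartan subgroup is compact, and the parameter is regular.

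There are only countably many discrete series. Hence some $\pi_\lambda$ occurs
discretely in $\mathrm L^2(X,\chi)$, with $\lambda\in wC$ for some $w\in W$. By
Lemmas \ref{square} and \ref{upper}, $e(wC)=1$. Thus the orbits of both $\xi_0$
and $w\xi_0$ meet $\Sigma_\R$. They have the same image in $\fc^\circ$, so they
coincide, by Lemma \ref{real}(a). Therefore $w$ is represented in $G_\R$, and
$\pi_\lambda\cong\pi_{w^{-1}\lambda}$. Since $w^{-1}\lambda\in C$, we conclude
that $m(C)\ge1$.
\end{proof}

\section{Proof of Corollary \ref{dichotomy}}

The members of the packet of $\lambda$ correspond to the pairs $(\beta,O)$,
where $O$ is a coadjoint orbit of $G_{\beta,\R}$ above $q(\lambda)$. This point
lies in $\fc^\circ$, by \eqref{rho}. Part (a) therefore follows from Theorem
\ref{orbit} and Lemma \ref{real}(a).

For part (b), let $\nu$ be any point of a chamber. Choose a real point $\xi$ of
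the twisted form of $\Sigma_{q(\nu)}$ given by Lemma \ref{real}(a). The
centralizer of $\xi$ is a compact Cartan subgroup of the twisted group. We
identify its roots with those of $T$ by a complex conjugacy which takes $\xi$
to $\nu$. For a root $\alpha$, put $\omega_\alpha(\nu):=-1$ if $\alpha$ is
compact for $\xi$, and $\omega_\alpha(\nu):=1$ otherwise. This function is
constant on chambers. By Theorem \ref{orbit}, our task is to compute
$\omega_\alpha(\lambda)$.

\begin{lem}\label{jump}
If $\nu$ and $\nu'$ lie in adjacent chambers separated by $\gamma^\perp$, with
$\gamma\in\Theta$, then
\[
  \omega_\alpha(\nu')=(-1)^{\la\alpha,\gamma\ra}\,\omega_\alpha(\nu).
\]
\end{lem}

\begin{proof}
Consider the complex twisted cotangent bundle of $H\backslash G$. It is
isomorphic to $G\times_{H_0}(\mathcal S\cap\Sigma)$, and so is affine. Let
$\mathbf Y$ be the inverse image of the regular set $\ft^*_{\mathrm{reg}}$
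under its moment map. This is a smooth affine symplectic $T$-variety over $\R$,
of dimension $2r$. By Lemma \ref{fibres}, its categorical quotient is
$\ft^*_{\mathrm{reg}}$, and its fibre $\mathbf Y_\nu$ is a $T$-torsor. Let
$t(\nu)$ be the class of this torsor in $H^1(\R,T)=T_\R[2]$.

Twisting $G$ by $t(\nu)$ gives the real form $G_{\beta(q(\nu))}$, and carries
$\nu$ to $\xi$. Twisting by $t\in T_\R[2]$ changes the compactness of $\alpha$
exactly when $\alpha(t)=-1$. So it suffices to show that
$t(\nu')=\gamma(-1)\,t(\nu)$.

Let $\nu_0$ be a generic point of the common wall. Write
$\gamma=w\gamma_D$, and take $b\in D$. In the notation of Lemma \ref{fibres},
the fibre of $Z_{w^{-1}\nu_0}$ over $b$ is an affine line. The group $H_b=\Gm$
has a fixed point on it. This gives a point $y\in\mathbf Y_{\nu_0}$ whose
stabilizer in $T$ is $S:=\gamma(\Gm)$.

The Lie algebra of every stabilizer in $\mathbf Y_{\nu_0}$ is annihilated by
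$\nu_0$. As $\nu_0$ is generic in $\gamma^\perp$, every such stabilizer has
dimension at most one. Hence $T\cdot y$ is closed. It is the unique closed
orbit in the fibre, and so is defined over $\R$. The map
$H^1(\R,T)\to H^1(\R,T/S)$ is surjective. After twisting by a suitable class
$t$, we may therefore take $y$ to be real.

The symplectic slice at $y$ has dimension two. The circle $S_\R$ acts on it
nontrivially, since $T$ acts generically freely. In the local normal form, the
component of the moment map along $\gamma$ is a definite quadratic form on the
real slice. Thus the twist of $\mathbf Y$ by $t$ has real points over one of the
two chambers. Now twist further by $\gamma(-1)$. The point $y$ stays real, the
real slice is multiplied by $i$, and the quadratic form changes sign. So the
twist by $\gamma(-1)t$ has real points over the other chamber.
\end{proof}

\begin{lem}\label{base}
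If the chamber of $\nu$ has a wall in the root hyperplane of $\alpha$, then
$\omega_\alpha(\nu)=1$.
\end{lem}

\begin{proof}
Let $\nu_0$ be a generic point of that wall. By (A3), $q(\nu_0)\in\fc^\circ$.
Let $\xi_0$ be a real point of the twisted form of $\Sigma_{q(\nu_0)}$. It is
regular by Lemma \ref{fibres}, so its nilpotent part is nonzero. The derived
algebra of the centralizer of its semisimple part is a real form of
$\mathfrak{sl}_2$ which contains this nilpotent element. It is therefore
$\mathfrak{sl}_2(\R)$.

By smoothness, we may choose the points $\xi$ so that they tend to $\xi_0$ as
$\nu$ tends to $\nu_0$ within its chamber. They are then conjugate, by real
elements near the identity, into the centralizer just considered. Their root
$\alpha$ belongs to its factor $\mathfrak{sl}_2(\R)$, and so is noncompact.
\end{proof}

Now let $\alpha$ be simple for $\lambda$. Choose a generic point $\nu$ in the
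chamber of $\lambda$, and move it along a segment to
$\half(\nu+s_\alpha\nu)$. The segment meets no root hyperplane before its end,
and crosses the hyperplanes $\gamma^\perp$ one at a time. Consider a quadruple
$\{\pm\gamma,\pm s_\alpha\gamma\}\subset\Theta_\alpha$, and put
\[
  a:=\la\lambda,\gamma\ra,\qquad b:=\la\lambda,s_\alpha\gamma\ra .
\]
Along the segment, the values of $\gamma$ and $s_\alpha\gamma$ move linearly to
their mean. The segment thus crosses exactly one of the two hyperplanes of the
quadruple if $ab<0$, and neither if $ab>0$. By Lemmas \ref{jump} and
\ref{base},
\[
  \omega_\alpha(\lambda)=(-1)^{n},
\]
where $n$ is the number of quadruples with $ab<0$.

On the other hand, the quadruple contributes $(-1)^{|a|+|b|+1}$ to
\eqref{eps}. Both $a$ and $b$ lie in $\half+\Z$, and
$a-b=\la\alpha,\gamma\ra\la\lambda,\alpha^\vee\ra$ has the parity of
$\la\lambda,\alpha^\vee\ra$. The contribution is therefore
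$(-1)^{\la\lambda,\alpha^\vee\ra}$ if $ab>0$, and
$-(-1)^{\la\lambda,\alpha^\vee\ra}$ if $ab<0$. Multiplying over the $q_\alpha$
quadruples, we obtain
\[
  \varepsilon(\half,V_\alpha(\lambda))
  =(-1)^{q_\alpha\la\lambda,\alpha^\vee\ra}\,\omega_\alpha(\lambda).
\]
This is part (b) of Corollary \ref{dichotomy}. \qed

\end{document}
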